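\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}

\title{Predicting the Independence Number of the Sparse Random Graph to Within Two Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\bf Abstract}\end{center}
\noindent
We extend two-point concentration of the independence number of $G_{n,p}$ to all $p\gg1/n$, with the two values now read off from the graph by an explicit message-passing recursion. For $p>n^{-1+\epsilon}$ the recursion can be replaced by a linear combination of finitely many small subgraph counts, and we find the range of $p$ in which subgraphs with at most $r$ edges suffice. It follows that for $m\gg n$ the independence number of $G_{n,m}$ is concentrated on two values exactly when $m\gg n^{5/4}\log n$, and is asymptotically normal below this threshold.

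\section{Introduction}

We write $\alpha(G)$ for the size of a largest independent set of a graph $G$. The binomial random graph on $[n]$ is $G_{n,p}$, and the uniform random graph with $m$ edges is $G_{n,m}$. A random variable is \emph{concentrated on two values} if there is a deterministic $k=k(n)$ such that it lies in $\{k,k+1\}$ with probability tending to one (whp). This paper asks how much we must know about $G_{n,p}$ in order to name two consecutive integers, one of which is whp its independence number.

For dense graphs we need to know nothing. Bollob\'as and Erd\H{o}s \cite{BE} and Matula \cite{M} proved two-point concentration for constant $p$. Frieze \cite{F} located $\alpha(G_{n,p})$ to within $o(1/p)$ for $1/n\ll p\ll1$. Bohman and Hofstad \cite{BH1} proved two-point concentration for $p>n^{-2/3+\epsilon}$, and later \cite{BH2} for $p\gg(\log n/n)^{2/3}$. Below this point it fails. This was first shown by Sah and Sawhney (see \cite{BH1}) and was sharpened in \cite{BH2} and by Chen and Guo \cite{CG}.

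The first obstruction is the fluctuation in the number of edges. Indeed, $\alpha(G_{n,m})$ is concentrated on two values for $m>n^{5/4+\epsilon}$ \cite{BH2}. Whether this persists for smaller $m$ is left open there, with arguments on both sides. One of them is the theorem of Ding, Sly and Sun \cite{DSS} that the independence number of a random regular graph of large constant degree has bounded fluctuations.

We show that one explicit statistic accounts for all of the obstructions. In Section~\ref{sec:surveys} we define a function $\Phi(G)$ by running $O(\log n/\log(np))$ rounds of a form of survey propagation on $G$. Our main result is the following.

\begin{thm}\label{main}
There are constants $d_0$ and $C$ with the following property. If $d_0\le np\le n^{2/5}$ and $G=G_{n,p}$, then there is a number $c=c(n,p)$ such that
\[ \EE\big(\alpha(G)-\Phi(G)-c\big)^2\le C \]
for $n$ sufficiently large. If $np\to\infty$ then whp $|\alpha(G)-\Phi(G)-c|\le\frac12+o(1)$, and hence
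\[ \alpha(G)\in\big\{\lfloor\Phi(G)+c\rfloor,\ \lfloor\Phi(G)+c\rfloor+1\big\}. \]
\end{thm}

\noindent
For $np>n^{2/5}$ the theorem of \cite{BH1} allows a constant in place of $\Phi$, so all $p\gg1/n$ are covered. The first assertion is an analogue of the bounded fluctuations in \cite{DSS} for $G_{n,c/n}$, where $\alpha$ itself fluctuates on the scale $\sqrt n$ \cite{BH1}.

When the degree is a power of $n$, much less information is needed. Let $\cL_r$ be the linear span of the constants and the numbers of copies of the graphs with at most $r$ edges. Set
\[ p_r=n^{-\frac{r+2}{r+3}}(\log n)^{\frac{2r+2}{r+3}},\qquad \sigma_r^2=\frac{n(\log d)^{2r+2}}{d^{r+3}},\qquad d=np. \]

\begin{thm}\label{counts}
Fix $r\ge0$ and let $G=G_{n,p}$.
\begin{itemize}
\item[(i)] If $p\gg p_r$ then there is $\Psi\in\cL_r$ such that whp $\alpha(G)\in\{\lfloor\Psi(G)\rfloor,\lfloor\Psi(G)\rfloor+1\}$.
\item[(ii)] If $1/n\ll p\ll p_r$ then $\min_{\Psi\in\cL_r}\EE(\alpha(G)-\Psi(G))^2=\Theta(\sigma_r^2)$, which tends to infinity.
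\end{itemize}
\end{thm}

\noindent
Part (i) for $r=0$ is the result of \cite{BH1,BH2}. So the exponents $-2/3$ and $-3/4$ of those papers begin a sequence $-2/3,-3/4,-4/5,\dots$ that exhausts the range $p>n^{-1+\epsilon}$. The case $r=1$ leads to an answer to the question about $G_{n,m}$.

\begin{thm}\label{gnm}
Suppose $m\gg n$ and set $d=2m/n$. Then $\alpha(G_{n,m})$ is concentrated on two values if and only if $m\gg n^{5/4}\log n$. If $m\ll n^{5/4}\log n$ and $k$ is a median of $\alpha(G_{n,m})$, then
\[ \frac{\alpha(G_{n,m})-k}{\sqrt{32n}\,(\log d)^2/d^2}\ \longrightarrow\ N(0,1)\quad\text{in distribution.} \]
\end{thm}

The papers \cite{BH1,BH2,DSS} apply the second moment method to a count of structures that represent clusters of independent sets. We work with the clusters themselves and compare $G$ with $G-v$. We show that the fraction of clusters in which a vertex is frozen is given by survey propagation, with a mean square error of order at most $1/n$ up to factors of $\log d$. This is accurate enough to add up along the vertex exposure martingale.

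Several ingredients come from earlier work. Survey propagation was introduced non-rigorously by M\'ezard, Parisi and Zecchina \cite{MPZ}, and its equations for the present problem appear in Weigt and Zhou \cite{WZ}. Clusters are defined through a gap in overlaps, as in \cite{CE,GS,CG}, and frozen and free vertices play the same roles as in \cite{DSS}. Proving decorrelation by a contracting recursion is in the spirit of Talagrand's cavity method \cite{T}. Our upper bound on the number of clusters follows \cite[Lemma 4.8]{CG}, and Sections~4 and~5 use the orthogonal decomposition of Janson \cite{J}.

Section~2 collects preliminary calculations and defines $\Phi$. Theorems~\ref{main}, \ref{counts} and~\ref{gnm} are proved in Sections~3, 4 and~5, and Section~6 lists some open questions.

\section{Preliminary Calculations}

Throughout, $G=G_{n,p}$ and $d_0\le d=np\le n^{2/5}$, where $d_0$ is a large constant and $n$ is large. We write $A\lesssim B$ if $A\le C(\log d)^CB$ for a constant $C$. Let $\gamma$ solve $d\gamma=2\log(e/\gamma)$. Then $e^{-d\gamma}=(\gamma/e)^2$, and $\gamma\sim2(\log d)/d$ as $d\to\infty$. Set
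\[ \tau=d^{-7/6},\quad \rho=d^{-8/7},\quad \theta=d\rho=d^{-1/7},\quad k_-=\lceil(\gamma-\tau)n\rceil,\quad \ell=\Big\lceil\frac{20\log n}{\log d}\Big\rceil. \]
Vectors indexed by $V\subseteq[n]$ are extended by zero. We use the normalizations
\[ \bar x=\frac1n\sum_ux_u,\qquad \la x,y\ra=\frac1n\sum_ux_uy_u,\qquad \|x\|^2=\la x,x\ra, \]
and $\|\Sigma\|^2=n^{-2}\sum_{u,v}\Sigma_{uv}^2$ for matrices. The neighborhood of a vertex or a set is denoted $\Gamma(\cdot)$.

\subsection{Large independent sets}

An independent set is \emph{large} if it has at least $k_-$ vertices. A graph $H$ on a subset of $[n]$ is \emph{good} if
\begin{itemize}
\item[(G1)] $\alpha(H)\le(\gamma+\tau)n$;
\item[(G2)] any two large independent sets satisfy $|S\cap T|\le\rho n$ or $|S\triangle T|\le\rho n$;
\item[(G3)] if $S$ is a large independent set, $A\cap S=\emptyset$ and $\rho n\le|A|\le2\rho n$, then $|\Gamma(A)\cap S|>|A|$.
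\end{itemize}
A good graph stays good when we add edges or delete vertices. Let $\cG$ be the event that $G$ is good and $\alpha(G)\ge(\gamma-3\tau/4)n$, and let $k_0$ be a median of $\alpha(G)$.

\begin{lem}\label{good}
We have $\PP(\cG)=1-O(n^{-20})$ and $\EE(\alpha(G)-k_0)^2=O(\gamma n)$.
\end{lem}

\begin{proof}
Let $Y_k$ count the independent $k$-sets. The bound $\EE Y_k\le(\frac{en}ke^{-p(k-1)/2})^k$ gives (G1). It also gives $\EE Y_k\le e^{O(\tau n\log d)}$ for $k\ge k_-$.

For $k_-\le k\le\gamma n$, the expected number of ordered pairs of independent $k$-sets with $i$ common vertices is $(\EE Y_k)^2F_i$, where $F_i\le\binom ki^2\binom ni^{-1}(1-p)^{-i^2/2}$. Put $u=i/k$ and $w=\min\{u,1-u\}$. As $pk/2\le\log(e/\gamma)\le\log(en/k)$, we have
\[ \log F_i\le k\big[-u\log u-2(1-u)\log(1-u)-u(1-u)\log(e/\gamma)+\gamma\big]+O(\log^2n). \]
The bracket is at most $-w(\log d)/25$ if $w\ge d^{-2/5}$, and it is always at most $O(d^{-2/5}\log d)$.

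By the first of these bounds, with probability $1-O(n^{-20})$ no two independent $k_-$-sets have $\min\{i,k_--i\}\ge\rho n/4$. Given (G1), passing to subsets yields (G2). By the second bound and the second moment method, $\PP(\alpha\ge\lfloor\gamma n\rfloor)\ge\exp(-O(\gamma nd^{-2/5}\log d))$. Talagrand's inequality \cite[Chapter 2]{JLR} gives
\[ \PP(\alpha\le k-t)\,\PP(\alpha\ge k)\le e^{-t^2/(4k)}. \]
Taking $t=\tau n/2$ proves the lower bound on $\alpha$, since $(\tau/\gamma)^2\gtrsim d^{-1/3}$. Applying the same inequality at the median bounds $\EE(\alpha-k_0)^2$.

Finally, the expected number of violations of (G3) with $|S|=k$ and $|A|=a$ is at most $\EE Y_k\binom na\binom kae^{-pa(k-a)}\le\EE Y_k\cdot O(\gamma^3/\rho^2)^a\le d^{-a/3}$.
\end{proof}

\subsection{Random products}

Let $\Gamma$ contain each element of $V\subseteq[n]$ independently with probability $p$. For $x\in[0,1]^V$ set
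\[ \Pi(x)=\prod_{u\in\Gamma}(1-x_u),\qquad \Pi'(x)=\sum_{u\in\Gamma}x_u\prod_{w\in\Gamma\setminus u}(1-x_w). \]
Call $x$ \emph{balanced} if $|\bar x-\gamma|\le2\rho$. We write $\mu(\cdot)$ for expectation with respect to a measure $\mu$.

\begin{lem}\label{kernel}
Let $q$ be balanced with $\|q\|^2\le4\rho$. Let $\mu$ be the law of a random balanced vector $x$ with covariance matrix $\Sigma$. Suppose that two independent samples satisfy $\la x,x'\ra\le4\rho$ except with probability $\kappa\le d^{-5}$. Put $y=x-q$ and
\[ \cE(\mu,q)=d^2\mu(\bar y)^2+d\|\mu(y)\|^2+d^2\|\Sigma\|^2+d^4\mu(\bar y^2)^2,\qquad \cE^+=\cE(\mu,q)+d/n+d^5\kappa. \]
Then $\cE^+=O(1)$ and $\EE\Pi(q)^j=O(\gamma^{2j})$ for $j\le4$. For $\Pi^*\in\{\Pi,\Pi'\}$ we have
\[ \EE\Pi^*(q)^2\lesssim\gamma^4,\qquad \EE\big(\mu(\Pi^*(x))-\Pi^*(q)\big)^2\lesssim\gamma^4\cE^+,\qquad \EE\|\mu(\Pi^*(x)y)\|^2\lesssim\gamma^4\cE^+/d. \]
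\end{lem}

\begin{proof}
Write $\cE=\cE(\mu,q)$. Since $\|\mu(x)\|^2$ and $\|\mu(xx^T)\|$ are $O(\rho)$, we have $\cE=O(1)$. Also $\EE\Pi(q)^j\le\exp(-jd\bar q+\binom j2d\|q\|^2)$.

For complex $t,t'$ within $1/\log d$ of $1$, put $\Pi_t(x)=\prod_{u\in\Gamma}(1-tx_u)$. For balanced $x,x'$ we have
\begin{equation}\label{pair}
\EE\,\Pi_t(x)\Pi_{t'}(x')=(1+O(p\log d))\exp\{-d(t\bar x+t'\bar x'-tt'\la x,x'\ra)\}.
\end{equation}
The exponential equals $Je^{\phi(y)+\phi'(y')+tt'dR}$, where $J=O(\gamma^4)$ is its value at $x=x'=q$ and
\[ \phi(y)=-dt\la y,1-t'q\ra,\qquad \phi'(y)=-dt'\la y,1-tq\ra,\qquad R=\la y,y'\ra. \]
By Cauchy--Schwarz $d\la x,q\ra\le1$. So $\phi$ and $\phi'$ are bounded, and so is $dR$ outside the exceptional pairs. Those pairs contribute $O(\kappa)$ to each expression below.

Let $\Lambda=\mu(yy^T)$. Then $\mu^{\otimes2}(R^2)=\|\Lambda\|^2=O(\cE/d^2)$, and the operator norm of $\Lambda$ is at most $\|\Lambda\|$. It follows that $|\mu(\phi)|$ and $\mu(|\phi|^2)$ are $O(\sqrt\cE)$. Hence
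\[ |\mu(e^\phi)-1|^2=O(\cE),\qquad \|\mu(e^\phi y)\|^2\le2\|\mu(y)\|^2+O\big(\mu(|\phi|^2)\|\Lambda\|\big)=O(\cE/d), \]
and likewise for $\phi'$. Up to an error $\lesssim\gamma^4(d/n+d^5\kappa)$, the expectation of $(\mu(\Pi_t(x))-\Pi_t(q))(\mu(\Pi_{t'}(x))-\Pi_{t'}(q))$ is
\[ J\Big[(\mu(e^\phi)-1)(\mu(e^{\phi'})-1)+\mu^{\otimes2}\big(e^{\phi+\phi'}(e^{tt'dR}-1)\big)\Big]. \]
Now $e^{tt'dR}-1=tt'dR+O(d^2R^2)$ and $\mu^{\otimes2}(e^{\phi+\phi'}R)=\la\mu(e^\phi y),\mu(e^{\phi'}y)\ra$. So this expression is $O(\gamma^4\cE)$. Similarly, up to an error smaller by a factor $d$,
\[ \EE\la\mu(\Pi_t(x)y),\mu(\Pi_{t'}(x)y)\ra=J\mu^{\otimes2}(e^{\phi+\phi'+tt'dR}R)=O(\gamma^4\cE/d). \]
Setting $t=t'=1$ proves the bounds for $\Pi$. Since $\Pi'=-\partial_t\Pi_t$ at $t=1$, Cauchy's estimate for $\partial_t\partial_{t'}$ proves those for $\Pi'$, at the cost of a factor $\log^2d$.
\end{proof}

\subsection{Defining and estimating the surveys}\label{sec:surveys}

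Given $\lambda\ge1$ and numbers $q_1,\dots,q_D\in[0,1]$, set
\begin{equation}\label{SP}
P=\prod_i(1-q_i),\quad P'=\sum_iq_i\prod_{j\ne i}(1-q_j),\quad \tilde b=\frac1{1+(\lambda-1)P},\quad f=\lambda P\tilde b,\quad \tilde z=P'\tilde b.
\end{equation}

We first choose $\lambda$. Consider the laws $\nu$ on $[0,1]$ with mean in $[k_0/n-\rho,k_0/n]$ and second moment at most $\rho$. Let $D$ be Poisson with mean $d$ and let the $q_i$ be independent samples from $\nu$. Then $\EE P=\Theta(\gamma^2)$, $\EE P^2=O(\gamma^4)$ and $\EE P'\lesssim\gamma^2$. The quantity $\EE(f+\tilde z/2)$ is strictly increasing in $\lambda$, so it equals $k_0/n$ for a unique $\lambda=\Theta(1/\gamma)$. For this $\lambda$ the law of $f$ lies in the same convex compact set of laws, and it depends continuously on $\nu$. By Schauder's theorem there is a fixed point. We fix one, call it $\nu$, and let $\lambda$, $a=\EE f$ and $\zeta=\EE\tilde z$ be its parameters. Thus
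\begin{equation}\label{params}
a+\zeta/2=k_0/n,\qquad \zeta\lesssim\gamma^2,\qquad \lambda=\Theta(1/\gamma),\qquad \lambda e^{-da}=(1+O(\theta))\gamma.
\end{equation}

Let $\cK_V=\{q\in[0,1]^V:\bar q=a,\ \|q\|^2\le4\rho\}$. For a graph $H$ on $V$, let $q^0(H)$ be the constant vector in $\cK_V$. In round $j\ge1$, apply (\ref{SP}) to the numbers $q^{j-1}_u(H-v)$, $u\in\Gamma(v)$, to obtain $P_v,P'_v,\tilde b_v,f_v,\tilde z_v$ for each $v\in V$. Then let $q^j(H)$ be the point of $\cK_V$ nearest to $f=(f_v)_{v\in V}$.

Let $\cF_v$ be the $\sigma$-field generated by $G[\{1,\dots,v\}]$. Using round $\ell+1$ on $G$, we define
\begin{equation}\label{Phi}
g_v=\log_\lambda\big(1+(\lambda-1)P_v\big),\qquad \Phi(G)=\sum_{v=1}^n\big(\EE[g_v\mid\cF_v]-\EE[g_v\mid\cF_{v-1}]\big).
\end{equation}

In what follows $H=G[V]$ for a deterministic set $V$ with $|V|\ge n-2\ell$. In statements about round $j$ we require $|V|\ge n-2\ell+j$. All bounds are uniform over such $V$. We write $\EE_v$ for conditional expectation given all pairs that do not contain $v$.

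\begin{lem}\label{surveys}
In round $j$, for $1\le j\le\ell+1$, we have
\[ \EE(\bar f-a)^2+\EE(\bar{\tilde z}-\zeta)^2\lesssim\frac1{dn}+d^{1-j},\qquad \EE\|q^j(H)-f\|^2\lesssim\frac{d^{1/7}}n+d^{3-j}. \]
\end{lem}

\begin{proof}
Let $H^w$ be $H$ with the pairs at $w$ resampled. Let $I_j$ be the largest value of $\EE\|q^j(H)-q^j(H^w)\|^2$. A change in $P$ and $P'$ alters $f$ and $\tilde z$ by at most $\lambda|\Delta P|+|\Delta P'|$. For $v\ne w$, the pair $vw$ changes with probability at most $2p$, and Lemma~\ref{kernel} for a point mass controls the change in the inputs. The vertex $v=w$ contributes $\lesssim\gamma^2/n$. Therefore
\[ \EE\|f(H)-f(H^w)\|^2+\EE\|\tilde z(H)-\tilde z(H^w)\|^2\lesssim d\gamma^2(I_{j-1}+1/n). \]
Projection onto a convex set is $1$-Lipschitz and $I_0=0$. So $I_j$ and the left side are $\lesssim1/(dn)$.

For any functions $h_v$ of $H$, the variables $Y_v=(1-\EE_v)h_v$ satisfy $\EE Y_vY_w=\EE[(1-\EE_w)Y_v\cdot(1-\EE_v)Y_w]$. Hence $\EE\bar Y^2\le\max_w\EE\|h(H)-h(H^w)\|^2$. This gives
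\begin{equation}\label{varlem}
\EE\Big(\frac1n\sum_v(h_v-\EE_vh_v)\Big)^2\lesssim\frac1{dn}\qquad\text{if $h_v=\tilde z_v$, or $h_v=\psi(f_v)$ with $\psi$ $1$-Lipschitz.}
\end{equation}

For a vector $q$ let $\pi_q=\frac1n\sum_{u\in[n]}\delta_{q_u}$. Let $\Delta(q)$ be the supremum of $|\int\psi\,d(\pi_q-\nu)|$ over $\psi$ with $|\psi'|,|\psi''|\le1$. Fix such a $\psi$, let $h$ be $\psi(f)$ or $\tilde z$, and put $q=q^{j-1}(H-v)$. We compare $\EE_vh_v$ with the expectation of $h$ under $\nu$ in two steps.

First replace the indicators of $u\in\Gamma(v)$, one at a time, by Poisson multiplicities of mean $p$. Each replacement costs $\lesssim p^2\gamma q_u$, for a total $\lesssim1/n$. The inputs now form a Poisson process of intensity $d\pi_q$.

Next interpolate linearly from $\pi_q$ to $\nu$. The derivative is $d\int\vartheta\,d(\nu-\pi_q)$, where $\vartheta(t)$ is the expectation of $h$ with one extra input $t$. Both laws have mean $a$, so the linear part of $\vartheta$ drops out. Differentiating (\ref{SP}) twice gives $|\vartheta''|=O(\lambda^2\EE P^2)=O(\gamma^2)$ for $h=\psi(f)$, and $|\vartheta''|=O(\lambda\EE P+\lambda^2\EE P^2)=O(\gamma)$ for $h=\tilde z$. So this step costs $O(d\gamma^2\Delta(q))$ and $O(d\gamma\Delta(q))$ respectively.

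We have $\psi(t)=\psi(0)+\psi'(0)t+\int_0^1\psi''(s)(t-s)_+ds$, so (\ref{varlem}) also controls the supremum over $\psi$. Writing $D_j$ for the largest value of $\EE\Delta(q^j(H))^2$, we get
\[ \EE\Delta(f)^2\lesssim\frac1{dn}+d^2\gamma^4D_{j-1},\qquad \EE(\bar{\tilde z}-\zeta)^2\lesssim\frac1{dn}+D_{j-1}. \]

We claim that $\Delta(q^j(H))\le4\Delta(f)$. The projection $q^\circ$ of $f$ onto $\{q\in[0,1]^V:\bar q=a\}$ moves all coordinates in the same direction, so $\Delta(q^\circ)\le\Delta(f)+|\bar f-a|\le2\Delta(f)$. If $q^\circ\in\cK_V$ we are done. Otherwise the test function $t^2/2$ shows that $\Delta(q^\circ)\ge3\rho/2$, whereas $\Delta(q)\le5\rho/2$ for all $q\in\cK_V$. This proves the claim. Induction now gives $D_j\lesssim1/(dn)+d^{-j}$, and the first assertion follows.

By scaling $x$ down or mixing it with the all-ones vector, we see that
\begin{equation}\label{dist}
\operatorname{dist}(x,\cK_V)^2=O(\rho/\gamma^2)(\bar x-a)^2\qquad\text{if }\|x\|^2\le2\rho\text{ and }|\bar x-a|\le4\rho.
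\end{equation}
This applies to $f$ when $\Delta(f)\le\rho/2$. Otherwise $\|f-q^j(H)\|^2=O(\rho+\Delta(f))=O(\Delta(f)^2/\rho)$. In both cases $\|f-q^j(H)\|^2\lesssim d^{8/7}\Delta(f)^2$.
\end{proof}

\section{Two-point concentration}

\subsection{Clusters}

In a good graph, $|S\triangle T|\le\rho n$ is an equivalence relation on the large independent sets. Its classes are the \emph{clusters}. The \emph{level} $s(C)$ of a cluster $C$ is the largest size of a member, and $\cM(C)$ is the family of members of that size. A vertex is \emph{frozen} if it lies in every member of $\cM(C)$, and \emph{free} if it lies in some but not all. Let $F$ and $U$ be the sets of frozen and free vertices, and let $x$ and $z$ be their indicator vectors. The members of $C$ that avoid $v$ form a cluster $C-v$ of $H-v$, of level $s(C)-x_v$.

For a vertex set $\Gamma$, let $I_\Gamma(C)$ indicate that some member of $\cM(C)$ avoids $\Gamma$. Let $J_\Gamma(C)$ indicate that this fails but some member of $C$ of size $s(C)-1$ avoids $\Gamma$. Then
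\begin{equation}\label{raise}
x_v(C)=I_{\Gamma(v)}(C-v),\qquad z_v(C)=J_{\Gamma(v)}(C-v).
\end{equation}

For $S\in\cM(C)$, a \emph{block} is a connected vertex set $K$ with $2\le|K|\le2\rho n$ such that
\[ \Gamma(K\setminus S)\cap S\subseteq K\qquad\text{and}\qquad|K\cap S|\le|K\setminus S|+1. \]
Choose $S\in\cM(C)$ to minimize the number of pairs of vertices that lie in a common block. We call these pairs \emph{linked} and denote their number by $L(C)$.

\begin{lem}\label{structure}
Let $C$ be a cluster of a good graph with $s=s(C)\ge k_-+3$.
\begin{itemize}
\item[(a)] $|F|\ge s-\rho n$ and $|U|\le2\rho n$.
\item[(b)] $I_\Gamma\le\Pi(x)$. If $\Gamma$ contains no linked pair then $I_\Gamma=\Pi(x)$ and $J_\Gamma=\Pi'(x)$.
\item[(c)] If $w\ne v$ and $x_w(C)\ne x_w(C-v)$, then $v$ and $w$ are linked.
\item[(d)] For free $v$ let $d_v=|\Gamma(v)\cap F(C-v)|$. The number $\chi_0(C)=s-|F|-|U|/2$ satisfies $|\chi_0(C)|\le\sum(1+d_v)$, where the sum is over free $v$ with $d_v\ne1$.
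\end{itemize}
\end{lem}

\begin{proof}
We use an argument of Hajnal \cite{H}. For $A$ disjoint from $S$, the function $\delta(A)=|\Gamma(A)\cap S|-|A|$ is submodular. By maximality it is non-negative on independent sets of size at most $\rho n$. For $T\in\cM(C)$ it follows that $\Gamma(T\setminus S)\cap S=S\setminus T$ and $\delta(T\setminus S)=0$. Therefore $\delta(A\cup(T\setminus S))\le\delta(A)$ for every $A$, and every union of sets $T\setminus S$ has $\delta\le0$. Adding these sets one at a time and using (G3), we get $|U\cap S|\le|U\setminus S|\le\rho n$. This proves (a).

No edge joins $F$ to $U$. So exchanging two members of $\cM(C)$ on a component of $H[U]$ gives two members of $\cM(C)$. Thus $\cM(C)$ is a product over these components, and the argument above shows that each component is a block.

Now suppose that $T\in C$ has size $s-1$ and misses two frozen vertices. For each component $K$ of $H[S\triangle T]$ the set $S\triangle K$ is independent, so $|K\cap S|-|K\setminus S|\ge0$. These numbers sum to $1$, and they are positive when $K$ contains a frozen vertex. Hence the two vertices lie in the same component, and that component is a block.

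If $\Gamma$ contains no linked pair, the product structure gives $T\in\cM(C)$ with $T\cap\Gamma=F\cap\Gamma$. Together with the previous paragraph this proves (b). Part (c) follows from the previous paragraph if $v$ is frozen, and from the product structure otherwise.

For (d), call adjacent free vertices \emph{partners} if every member of $\cM(C)$ contains exactly one of them. A free vertex $v$ has exactly $d_v$ partners. Remove from $U$ the vertices with $d_v\ne1$ and their partners. What remains splits into pairs of partners, so exactly half of it lies in $S$.
\end{proof}

For $k\ge k_-$ let $N_k$ be the number of clusters of level at least $k$. Let $\mu_k$ be the uniform measure on them, and put $\lambda_k=N_{k-1}/N_k$. Let $K_M$ be the largest $k$ with $N_k\ge M$, or $k_-$ if there is none. In good graphs $N_{k+1}(H)\le N_k(H-v)\le N_k(H)$, and adding edges cannot increase $N_k$. In particular, deleting a vertex lowers $K_M$ by at most one.

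\subsection{The number of clusters near the top}

\begin{lem}\label{top}
Write $\alpha=\alpha(H)$ and $N_k=N_k(H)$.
\begin{itemize}
\item[(i)] For $1\le h\le50\ell$ we have $\EE[1_\cG/N_{\alpha-h}]\le O(\gamma)^h\le d^{-h/2}$.
\item[(ii)] For $1\le h\le3\ell$ we have $\PP(\cG,\ N_{\alpha-h}\ge d^{4h})\le d^{-h/2}$.
\item[(iii)] For fixed $h$ and $\eta\in(0,1)$ there is a constant $B$ such that, as $d\to\infty$, $\PP(\cG,\ N_{\alpha-h}\ge B\lambda^{h+1})=O(2^h\eta)$.
\end{itemize}
\end{lem}

\begin{proof}
Fix a cluster $C$ of level $\alpha$. There are at least $(\gamma n/2)^h$ sequences $v_1,\dots,v_h$ in which each $v_i$ is frozen in $C-v_1-\dots-v_{i-1}$. For such a sequence put $H'=H-\{v_1,\dots,v_h\}$ and $k=\alpha-h$. Then $\alpha(H')-h\le k\le\alpha(H')$ and $N_k(H')\le N_k$, and the level of the cluster rises each time one of the $v_i$ is put back.

So $(\gamma n/2)^h/N_{\alpha-h}$ is at most the sum, over all sequences and the $h+1$ possible values of $k$, of the fraction of clusters counted by $N_k(H')$ that rise $h$ times, all the graphs involved being good. A rise requires the new vertex to have no frozen neighbor. This has conditional probability $O(\gamma^2)$, and (i) follows.

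For the upper bounds, let $u=h+t\le6\ell$ and $u\le w\le u+1/\gamma$. Form $H^+$ by adding a set $W$ of $w$ new vertices, with edge probability $p$. Put $\beta=(1-p)^{\alpha-h}=\Theta(\gamma^2)$, and suppose that $Q=N_{\alpha-h}\binom wu\beta^u\ge1$. Choose an independent set of size $\alpha-h$ in each cluster counted by $N_{\alpha-h}$. Let $Y$ count the ways to extend one of these to an independent set using $u$ vertices of $W$. Given $H$, property (G2) yields
\[ \EE Y=(1-o(1))Q,\qquad \EE Y^2\le Q^2(1-p)^{-u\rho n}+Q(1+(w-u)\beta)^u\le2^{u+1}Q^2. \]
So $\alpha(H^+)\ge\alpha+t$ with conditional probability at least $2^{-u-2}$. In that case every maximum independent set of $H^+$ has at least $t$ vertices in $W$, and $\alpha(H^+)\le2\gamma n$. By the symmetry of $H^+$, this has probability at most $\binom wt(3\gamma)^t$. Hence $\PP(\cG,\ Q\ge1)\le2^{u+2}\binom wt(3\gamma)^t$. Take $t=h$ and $w=2h$ for (ii). Take $t=1$ and $w=\lceil\eta/\gamma\rceil$ for (iii).
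\end{proof}

Set $M_*=d^{15\ell}$. By (i) and (ii), with probability $1-O(n^{-10})$ we have
\begin{equation}\label{window}
N_{\alpha-3\ell}<M_*\qquad\text{and}\qquad N_{\alpha-40\ell}\ge\lambda^2M_*.
\end{equation}
From now on $M$ is $1$ or $M_*$. On $\cG$ we have $K_1=\alpha$.

\subsection{Linked pairs are rare}

Say that $(H,k)$ is \emph{regular} if $H$ is good, $k\ge k_-+5$ and $N_k\ge d^5$. The next lemma is proved by switching, using the fact that adding edges can only decrease the number of clusters.

\begin{lem}\label{links}
For any integer $h$ and $k=K_M(H)-h$, we have $\EE[\mu_k(L)\,1\{(H,k)\text{ regular}\}]\lesssim n/d^2$.
\end{lem}

\begin{proof}
If $H$ is good and $S\in\cM(C)$ for a cluster $C$, set
\[ W(H,S)=\frac1{|\cM(C)|}\sum_{i=k_-}^{|S|}\frac{2^{-|i-K_M(H)+h|}}{N_i(H)}. \]
Otherwise set $W(H,S)=0$. Then $\sum_SW(H,S)\le3$. Let $B_j(H,S)$ count the blocks with $j$ vertices outside $S$. As $\mu_k(L)\le\sum_SW(H,S)\sum_j(2j+1)^2B_j(H,S)$, it suffices to show that
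\begin{equation}\label{blocks}
\EE\sum_SW(H,S)B_j(H,S)\le\gamma n\big((\log d)^{O(1)}/d\big)^j.
\end{equation}

Let $K$ be such a block, and put $A=K\setminus S$, $B=K\cap S$ and $t=\lfloor d\gamma\rfloor$. Form $H^*$ by joining each vertex of $A$ to $t$ vertices of $S\setminus B$. All these edges are new. The total probability of the resulting graphs is at least that of $H$ multiplied by
\[ \Big(\binom{|S\setminus B|}tp^t\Big)^j\ge\Big(\frac{(t-1)^t}{t!}\Big)^j\ge\big(d^2/(\log d)^{O(1)}\big)^j. \]
The graph $H^*$ is good and $S$ is still maximum in its cluster. Neither $|\cM(C)|$ nor any $N_i$ has increased. Since $H^*-A=H-A$, the value of $K_M$ has changed by at most $j$. Therefore $W(H^*,S)\ge2^{-j}W(H,S)$.

We can recover $H$ from $H^*$, $S$ and $K$. In $H^*$ the set $K$ is connected, $1\le|B|\le j+1$, and each vertex of $A$ has exactly $t$ neighbors in $S\setminus B$. We now count the sets $K$ with these properties.

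Suppose first that the degrees of the vertices of $K$ sum to at most $20dj$. Explore $K$ from a vertex of $B$. At each vertex, scan its undiscovered neighbors outside $S$, and record in a binary string which of them lie in $K$. At each vertex of $A$, do the same in a second string for its undiscovered neighbors in $S$. The strings have lengths at most $20dj$ and $j(t+1)$, and each has at most $j$ ones. Together with the starting vertex they determine $K$. So there are at most $2\gamma n(20ed)^j(e(t+1))^j$ such sets.

For larger degree sums we ignore $S$ and count connected sets of size between $j+1$ and $2j+1$. Such a set has a spanning tree and meets at least $9dj$ further edges. By Chernoff's bound the expected number is at most $n\sum_{i\le2j+1}(ed)^ie^{-3dj}\le ne^{-dj}$. Combining the two counts with $\sum_SW(H^*,S)\le3$ gives (\ref{blocks}).
\end{proof}

\subsection{Adding a vertex}

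If $(H,k)$ is regular then Lemma~\ref{kernel} applies to $\mu_k$ and any $q\in\cK_V$, with $\kappa=1/N_k$. Moreover, (G2) and Lemma~\ref{structure}(a) give
\begin{equation}\label{apriori}
\|\mu_k(x)\|^2\le2\rho,\qquad\|\mu_k(z)\|^2\le2\rho,\qquad\|\Sigma\|=O(\rho),\qquad|\bar x-a|\le4\rho.
\end{equation}
We measure the errors by
\[ \cE^j(H,k)=\cE(\mu_k,q^j(H)),\qquad\cR(H,k)=\Big(\frac{\lambda_k-\lambda}{\lambda_k+\lambda}\Big)^2, \]
and set both equal to $1$ if $(H,k)$ is not regular. Let $\cE_{j,h}$ and $\cR_{j,h}$ be their largest expectations at $k=K_M(H)-h$, over the sets $V$ allowed in round $j$.

\begin{lem}\label{step}
Let $1\le j\le\ell+1$ and $|h|\le50\ell$. Put
\[ S_{j,h}=\frac dn+d^{3-j}+\max_V\EE\min\Big\{1,\frac{d^5}{N_{K_M-h+1}}\Big\}, \]
where the minimum is read as $1$ outside $\cG$. Let $\cE_*=S_{j,h}+\max\cE_{j-1,h'}$ and $\cR_*=\max\cR_{j-1,h'}$, with maxima over $h-1\le h'\le h+2$. Then
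\[ \cE_{j,h}\lesssim\theta\cE_*+\cR_*/d+S_{j,h},\qquad\cR_{j,h}\lesssim\cE_*+\cR_*/d. \]
\end{lem}

\begin{proof}
Let $k=K_M(H)-h$ and $\mu=\mu_k$. We work on the event that $\cG$ and (\ref{window}) hold and $N_{k+1}\ge d^5$. Its complement contributes $O(S_{j,h})$. On this event $(H-v,i)$ is regular for every $v$ and $k-2\le i\le k$.

A superscript $v$ refers to $H-v$, and $y^v=x^v-q^{j-1}(H-v)$. We abbreviate $I=I_{\Gamma(v)}$ and $J=J_{\Gamma(v)}$, and put
\[ \pi_i=\mu^v_i(I),\qquad b_i=N_i(H-v)/N_i(H)\le1,\qquad\omega_{i,v}=\mu_i(x_v). \]
By (\ref{raise}) we have the exact identities
\begin{equation}\label{cavity}
1/b_i=1-\pi_i+\lambda_i^v\pi_{i-1},\qquad\omega_{i,v}=\lambda_i^v\pi_{i-1}b_i=\lambda_i\pi_{i-1}b_{i-1},\qquad\mu_i(z_v)=b_i\mu^v_i(J).
\end{equation}
Let $\varepsilon_v=\max_i|\pi_i-P_v|$ and $\varrho_v=\max_i\cR(H-v,i)^{1/2}$ over $k-2\le i\le k$, and set $w_v=3\lambda\varepsilon_v+\lambda\varrho_vP_v$. For $i\in\{k-1,k\}$ we have
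\begin{equation}\label{bdiff}
b_i-\tilde b_v=b_i\tilde b_v\big[(\pi_i-P_v)+\lambda(P_v-\pi_{i-1})+(\lambda-\lambda^v_i)\pi_{i-1}\big].
\end{equation}
Since $|\lambda-\lambda_i^v|\le\varrho_v(\lambda+\lambda_i^v)$, it follows that
\begin{equation}\label{bbound}
|b_i-\tilde b_v|\le\tilde b_v(b_iw_v+\varrho_v\omega_{i,v}).
\end{equation}

\medskip\noindent{\bf Averaging over $\Gamma(v)$.}
The levels $k-2,k-1,k$ are among the four levels $K_M(H-v)-h'$, which depend only on $H-v$. To bound a non-negative quantity we sum over those of the four levels that are regular, and then use that $\Gamma(v)$ is independent of $H-v$.

By Lemma~\ref{structure}(b), the difference $\Pi(x^v)-I$ is non-negative, and it vanishes unless $\Gamma(v)$ contains a linked pair and no frozen vertex. The frozen sets of two distinct clusters have a union of size at least $2\gamma n-O(\rho n)$. So the square of $\mu_i^v(\Pi(x^v)-I)$ has conditional expectation $O(\gamma^4p^2\mu^v_i(L)+1/N_i^v)$. Samples from distinct clusters have inner product $O(1/d)$ after centering, so
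\[ \|\mu_i^v((\Pi(x^v)-I)y^v)\|^2\le O(1/d)\,\mu_i^v(\Pi(x^v)-I)^2+1/N_i^v. \]
Lemma~\ref{links} gives $\EE p^2\mu_i^v(L)\lesssim1/n$. Lemma~\ref{kernel} now yields
\begin{gather}
\EE\varepsilon_v^2+\EE\big(\mu_k^v(\Pi'(x^v))-P'_v\big)^2\lesssim\gamma^4\cE_*,\qquad
\EE\|\mu^v_i(Iy^v)\|^2+\EE\|\mu_k^v(\Pi'(x^v)y^v)\|^2\lesssim\gamma^4\cE_*/d,\notag\\
\EE\varrho_v^2(P_v^2+P_v'^2)\lesssim\gamma^4\cR_*,\qquad\EE\varrho_v^2P_v^4\lesssim\gamma^8\cR_*,\qquad\EE w_v^2\lesssim\gamma^2(\cE_*+\cR_*).\label{wbound}
\end{gather}
Also $\pi_i^2$ has conditional expectation $\lesssim\gamma^4$. Finally, put
\[ \mathcal D=\frac1n\mu(|\chi_0|)+\frac1n\sum_v\mu^v_k\big(|J-\Pi'(x^v)|\big). \]
If $v$ is free and $d_v\ne1$, then $\Gamma(v)$ contains a pair that is linked in $C-v$. So Lemma~\ref{structure}(b),(d) and Lemma~\ref{links} give $\EE\mathcal D\lesssim1/n$.

We now estimate $\cR$ and the four terms of $\cE$. Write $\omega=\mu(x)$ and $\bar y=\bar x-a$. By (\ref{params}), every cluster satisfies
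\begin{equation}\label{sumrule}
\bar y=\frac{s-k_0-\chi_0}n-\frac{\bar z-\zeta}2.
\end{equation}
Since $\alpha(H)-100\ell\le k\le s\le\alpha(H)$, Lemma~\ref{good} gives $\EE\mu((s-k_0)^2)=O(\gamma n)$.

\medskip\noindent{\bf The mean.}
From (\ref{cavity}) and (\ref{bdiff}),
\[ |\mu(z_v)-\tilde z_v|\le2|\mu^v_k(J)-P'_v|+\mu(z_v)w_v+\varrho_vP'_v\omega_v. \]
We average over $v$, and apply Cauchy--Schwarz and (\ref{apriori}) to the last two terms. With (\ref{sumrule}) and Lemma~\ref{surveys}, this gives $|\mu(\bar y)|\le Z+O(\mathcal D)$, where
\[ \EE Z^2\lesssim\gamma^4\cE_*+\rho\gamma^2(\cE_*+\cR_*)+S_{j,h}/d^2. \]
As $|\mu(\bar y)|\le4\rho$, we have $\mu(\bar y)^2\le Z^2+O(\rho\mathcal D)$. Therefore
\begin{equation}\label{mean}
d^2\EE\mu(\bar y)^2\lesssim\rho(\cE_*+\cR_*)+S_{j,h}.
\end{equation}

\medskip\noindent{\bf The ratio.}
Let $\xi_v=\pi_{k-1}b_{k-1}$ and $\tilde\xi_v=P_v\tilde b_v$, so that $\omega=\lambda_k\xi$ and $f=\lambda\tilde\xi$. By (\ref{bbound}),
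\[ |\xi_v-\tilde\xi_v|\le4\varepsilon_v+\varrho_vP_v(\lambda P_v+\omega_{k-1,v}). \]
Using $\omega_{k-1,v}\le1$ for the first bound below, and Cauchy--Schwarz with (\ref{apriori}) for the second, we get
\[ \EE\|\xi-\tilde\xi\|^2\lesssim\gamma^4(\cE_*+\cR_*),\qquad\EE(\bar\xi-\bar{\tilde\xi})^2\lesssim\gamma^4(\cE_*+\rho\cR_*). \]
Now $\bar\omega\ge\gamma/2$ and $\bar\omega(\lambda/\lambda_k-1)=\lambda(\bar\xi-\bar{\tilde\xi})+(\bar f-a)-\mu(\bar y)$. So (\ref{mean}) and Lemma~\ref{surveys} give
\begin{equation}\label{ratio}
\EE\cR(H,k)\le\EE(\lambda/\lambda_k-1)^2\lesssim\cE_*+\rho\cR_*.
\end{equation}

\medskip\noindent{\bf The marginals.}
We have $\omega-f=(1-\lambda/\lambda_k)\omega+\lambda(\xi-\tilde\xi)$. Projection is $1$-Lipschitz, so $\|\omega-q^j(H)\|\le\|\omega-f\|+\operatorname{dist}(\omega,\cK_V)$. By (\ref{dist}), (\ref{apriori}), (\ref{mean}) and (\ref{ratio}),
\[ d\,\EE\|\omega-q^j(H)\|^2\lesssim\theta\cE_*+\cR_*/d. \]

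\medskip\noindent{\bf The covariances.}
The diagonal contributes $O(\rho/n)$ to $\|\Sigma\|^2$. For $u\ne v$ we have
\[ \Sigma_{vu}=\mu\big((x_v-\omega_v)y^v_u\big)+\mu\big((x_v-\omega_v)(x_u-x^v_u)\big). \]
By Lemma~\ref{structure}(c), the squares of the second terms sum to at most $2\mu(L)$. The first terms form the vector
\[ (1-\omega_v)\lambda_kb_{k-1}\mu^v_{k-1}(Iy^v)-\omega_vb_k\mu^v_k((1-I)y^v). \]
Its norm is at most $\lambda_k\|\mu^v_{k-1}(Iy^v)\|+\lambda_k\pi_{k-1}\|\mu^v_k(y^v)\|+\|\mu^v_k(Iy^v)\|$. On the event $\lambda_k\le2\lambda$, the square of this has expectation $\lesssim\gamma^2\cE_*/d$. If $\lambda_k>2\lambda$ then $\cR(H,k)\ge1/9$, and we use $\|\Sigma\|=O(\rho)$ and (\ref{ratio}). Altogether
\[ d^2\EE\|\Sigma\|^2\lesssim\cE_*/d+\theta^2(\cE_*+\rho\cR_*)+d/n. \]

\medskip\noindent{\bf The size of the frozen set.}
Multiply (\ref{sumrule}) by $\bar y$ and apply $\mu$. We have $\mu(z_v\bar y)=b_k\mu^v_k(J\bar y^v)+\mu(z_v(\bar y-\bar y^v))$. By Lemma~\ref{structure}(c), the last term averages over $v$ to at most $2\mu(L)/n^2$ in absolute value. Hence $\mu(\bar y^2)\le Z'+O(\rho\mathcal D+\mu(L)/n^2)$, where
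\[ Z'=\frac{4\rho}n\mu(|s-k_0|)+\zeta|\mu(\bar y)|+\frac1n\sum_v\|\mu^v_k(\Pi'(x^v)y^v)\|. \]
Since $\mu(\bar y^2)=O(\rho^2)$, we obtain
\[ d^4\EE\mu(\bar y^2)^2\lesssim d^4\EE Z'^2+d^4\rho^3/n\lesssim\cE_*/d+\EE\mu(\bar y)^2+d/n. \]
These five estimates prove the lemma.
\end{proof}

\begin{lem}\label{iterate}
If $M=M_*$ and $|h|\le10$, then $\cE_{\ell,h}+\cR_{\ell,h}\lesssim d/n$. If $M=1$ and $1\le h\le45\ell$, then $\cR_{\ell,h}\lesssim d/n+d^{3-h/8}$.
\end{lem}

\begin{proof}
Put $T_{j,h}=\cE_{j,h}+\theta\cR_{j,h}$. As $1/d\le\theta^2$, Lemma~\ref{step} gives
\[ T_{j,h}\le d^{-1/8}\max_{h-1\le h'\le h+2}T_{j-1,h'}+(\log d)^{O(1)}S_{j,h}. \]
We iterate this, noting that $T_{0,h}=O(1)$ and $d^{-\ell/8}\le n^{-5/2}$. For $M=M_*$, by (\ref{window}) every level that occurs is at most $\alpha-\ell$, so Lemma~\ref{top}(i) makes the last term of $S_{j,h}$ negligible. For $M=1$, that term is $O(\min\{1,d^{5-(h-1)/2}\}+n^{-20})$. So in rounds $\ell-1$ and $\ell$ we have $T\lesssim d/n$ in the first case and $T\lesssim d/n+d^{2-h/8}$ in the second. One more use of the second inequality in Lemma~\ref{step} gives the bounds on $\cR_{\ell,h}$.
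\end{proof}

\subsection{A smoothed independence number}

Let $\chi$ be the distribution function of the sum of two independent uniform variables on $[0,1]$. Both $\chi$ and $\chi'$ are $1$-Lipschitz, $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[2,\infty)$, and $\sum_{i\ge1}\chi(t-i)=t-3/2$ for $t\ge3$. For good $H$ define
\[ X(H)=k_-+\sum_{i>k_-}\chi\big(\log_\lambda(N_i/M_*)\big), \]
and put $X(H)=k_0$ otherwise. Write $X=X(G)$ and $c_*=\log_\lambda M_*+1$.

\begin{lem}\label{increments}
The variables $\Delta_v=X(G)-X(G-v)-g_v$ satisfy $\sum_v\EE\Delta_v^2\lesssim\theta$.
\end{lem}

\begin{proof}
Let $K=K_{M_*}(G)$. By (\ref{window}) and Lemma~\ref{top}(i), we may assume that $\cG$ holds and that the levels within $6$ of $K$ are regular in $G$ and in every $G-v$, as this fails with probability $O(n^{-7})$. We use the notation of Lemma~\ref{step} for round $\ell+1$, with $\varepsilon_v$ and $\varrho_v$ now maxima over $|i-K|\le5$. Let $\eta^2$ and $\omega_v^+$ be the maxima of $\cR(G,i)$ and $\omega_{i,v}$ over $|i-K|\le4$. Lemma~\ref{iterate} and (\ref{wbound}) give $\EE\eta^2\lesssim d/n$ and $\EE w_v^2\lesssim1/(dn)$. So it suffices to prove
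\begin{equation}\label{goal}
\sum_v\Delta_v^2\lesssim\sum_vw_v^2+n\rho\eta^2.
\end{equation}
Note that $g_v=-\log_\lambda\tilde b_v$, that $b_i\ge\max\{1-\omega_{i,v},1/\lambda_{i+1}\}$, and that $\|\omega^+\|^2=O(\rho)$.

Suppose first that $\eta\le1/3$, so that $\lambda/2\le\lambda_i\le2\lambda$ for $|i-K|\le4$. Put $\beta_i=-\log_\lambda b_i$, $t_i=\log_\lambda(N_i/M_*)$ and $t=t_K$. Then
\[ X(G)-X(G-v)=\sum_{i=K-3}^{K+1}\big[\chi(t_i)-\chi(t_i-\beta_i)\big],\qquad g_v=\sum_{j=-1}^3\big[\chi(t+j)-\chi(t+j-g_v)\big]. \]
Here $t_{K-j}=t+j+O(\eta)$ and $\beta_i=O(\omega_v^+)$. By (\ref{cavity}) we have $\omega_{i,v}\le2\lambda(P_v+\varepsilon_v)$. So (\ref{bbound}) gives $|b_i/\tilde b_v-1|=O(w_v)$, and since $b_i\ge1/(2\lambda)$ it follows that $|\beta_i-g_v|=O(w_v)$. Hence $|\Delta_v|=O(w_v+\eta\omega_v^+)$, which implies (\ref{goal}).

Now suppose that $\eta>1/3$. By (\ref{bbound}), $g_v=O(1-\tilde b_v)=O(\omega_v^++w_v)$. Level $i$ contributes to $X(G)-X(G-v)$ only if $N_i\ge M_*$ and $N_{i+1}<\lambda^2M_*$. Its contribution is at most $2/N_i$ times the number of clusters of level exactly $i$ in which $v$ is frozen. Therefore
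\[ 0\le X(G)-X(G-v)\le2\sum_Cu_Cx_v(C), \]
where $u_C\le1/M_*$ and $\sum_Cu_C=\sum_i(1-N_{i+1}/N_i)=O(\log\lambda)$, the last sum being over contributing levels. By (G2) the squares of the right side sum over $v$ to $\lesssim n\rho$. This proves (\ref{goal}).
\end{proof}

\begin{lem}\label{close}
We have $\EE(\alpha(G)-X-c_*)^2=O(1)$. If $d\to\infty$ then whp $|\alpha(G)-X-c_*|\le\frac12+o(1)$.
\end{lem}

\begin{proof}
For $1\le h\le2\ell$ let $\cA_h$ be the event that $\cG$ and (\ref{window}) hold and $\sum_{i=h}^{45\ell}\cR(G,\alpha-i)^{1/2}\le1/10$. By Lemma~\ref{iterate} and Markov's inequality,
\begin{equation}\label{Ah}
1-\PP(\cA_h)\lesssim\ell\sqrt{d/n}+d^{2-h/16}.
\end{equation}
On $\cA_h$ we have $N_{\alpha-i}=\Theta(\lambda^{i-h}N_{\alpha-h})$ for $h\le i\le45\ell$. Substituting this in the definition of $X$ gives
\begin{equation}\label{Xalpha}
X+c_*-\alpha=\log_\lambda(N_{\alpha-h}/\lambda^h)-\tfrac12+O(1/\log d).
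\end{equation}
By Lemma~\ref{top}(ii), $\PP(|X+c_*-\alpha|>6h)\le n^{-1/4}+d^{3-h/16}$. Moreover $|X+c_*-\alpha|=O(\ell)$ whenever $\cG$ and (\ref{window}) hold. Summing over $h$ proves the first assertion.

For the second, take $h=100$. By Lemma~\ref{top}(i),(iii), the logarithm in (\ref{Xalpha}) lies whp between $-o(1)$ and $1+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
As $X(G-v)$ does not depend on the pairs at $v$, it has the same conditional expectation given $\cF_v$ and given $\cF_{v-1}$. By (\ref{Phi}),
\[ X-\EE X-\Phi=\sum_v\big(\EE[\Delta_v\mid\cF_v]-\EE[\Delta_v\mid\cF_{v-1}]\big). \]
The summands are orthogonal, so Lemma~\ref{increments} gives $\EE(X-\EE X-\Phi)^2\lesssim d^{-1/7}$. The theorem now follows from Lemma~\ref{close}, with $c=\EE X+c_*$.
\end{proof}

\section{Small subgraph counts}

In this section we prove Theorem~\ref{counts}. Assume that $d\to\infty$, and put $\delta=\gamma\sqrt d$ and $A_{uv}=1\{uv\in G\}-p$. The products $\prod_{e\in J}A_e$, over edge sets $J$, form an orthogonal basis for the functions of $G$. We write $Y^{>r}$ for the part of $Y$ with $|J|>r$, and $\|Y\|_b=(\EE|Y|^b)^{1/b}$. The operator $1-\EE_v$ keeps the terms in which $J$ meets $v$, and
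\begin{equation}\label{local}
(1-\EE_v)X=(1-\EE_v)(g_v+\Delta_v).
\end{equation}

Fix $s\ge2$. A sum $Q_0+\dots+Q_s$ is \emph{graded} if each $Q_i$ is a polynomial in the $A_e$ of degree at most $i$, with $\|Q_i\|_b=O(\delta^i)$ for every fixed $b$. A product of graded sums is graded, up to an error $O(\delta^{s+1})$ in every $L^b$.

\begin{lem}\label{expand}
If $s\le\ell/4$ then there is a graded sum $Y_0+\dots+Y_s$ such that
\[ \Big\|g_v-\frac\gamma{\log\lambda}\sum_{i=0}^sY_i\Big\|_2^2\lesssim d^{-s-2}+\frac{d^{-6/7}}n. \]
Up to an error $o(\delta^i)$ in $L^2$, we have $Y_i=(-\gamma)^i\sum_{|T|=i}\prod_{u\in T}A_{vu}+Y_i'$, where each term of $Y_i'$ has fewer than $i$ edges at $v$. We may take $Y_2'=\gamma^2\sum_u\sum_{w\ne v}A_{vu}A_{uw}$.
\end{lem}

\begin{proof}
We approximate $q^{\ell-s+i}_u$ by $\gamma Q_u$, for $i=0,\dots,s$, where $Q_u$ is graded with constant term $1+o(1)$ and the construction is symmetric in the vertices. Let $\epsilon_i=\EE\|q^{\ell-s+i}-\gamma Q\|^2$. We start with $Q_u=1$, so $\epsilon_0=O(\rho)$.

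Consider the next round at a vertex $v$, with input $q$ computed in $H-v$. Let $\mathsf e_t$ be the $t$-th elementary symmetric polynomial and $\hat q_u=q_u/(1-pq_u)$. Since $\bar q=a$,
\[ P_v=\prod_u(1-pq_u-A_{vu}q_u)=e^{-da}(1+O(p))\sum_{t\ge0}(-1)^t\mathsf e_t\big((A_{vu}\hat q_u)_u\big). \]
Let $q'$ be $\gamma Q$ truncated to $[0,2\gamma]$. The truncation changes $Q$ by less than any fixed power of $\delta$ in every $L^b$. By orthogonality, replacing $\hat q$ by $q'$ changes the last sum, in conditional mean square, by at most
\[ \sum_t\frac{d^t}{t!}\|\hat q^{\otimes t}-q'^{\otimes t}\|^2=O(d\|\hat q-q'\|^2). \]
Dropping the terms with $t>s$ then costs $O(\delta^{s+1})$ in $L^2$. In the remaining terms we replace $q'$ by $\gamma Q$.

Suppose that coefficients $c_T$ are independent of the pairs at $v$. For even $b$ we have
\[ \Big\|\sum_{|T|=t}c_T\prod_{u\in T}A_{vu}\Big\|_b=O(d^{t/2})\max_T\|c_T\|_b, \]
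because a non-zero term in the $b$-th moment involves at most $bt/2$ distinct vertices $u$. So the result of our replacements is graded, if we give each factor $\gamma A_{vu}$ grade one. Thus $e^{da}P_v$ is approximated by a graded sum $Z$ with constant term $1$, with mean square error $O(d\epsilon_i+\delta^{2s+2}+p^2)$.

Now regard $f_v$ and $g_v\log\lambda$ as functions of $e^{da}P_v\ge0$, extended by zero to negative arguments. By (\ref{params}) both are $O(\gamma)$-Lipschitz. At $1$ their values and first derivatives are $(1+o(1))\gamma$. On $[1/2,3/2]$ their higher derivatives are $O(\gamma^2)$. The probability that $Z$ leaves this interval is less than any fixed power of $\delta$. Taylor's theorem therefore approximates each of them by $\gamma$ times a graded sum whose $i$-th term is $(1+o(1))Z_i+O(\gamma\delta^i)$. The mean square error is $\lesssim\epsilon_i/d+d^{-s-3}+n^{-2}$.

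By Lemma~\ref{surveys} we get $\epsilon_{i+1}\lesssim\epsilon_i/d+d^{-s-3}+d^{1/7}/n$, and so $\epsilon_s\lesssim d^{-s-1}+d^{1/7}/n$. One more round gives the approximation of $g_v$. The form of $Y_i$ can be read off from $Z$, since after the first round the term of grade one in $Q_u$ is $-(1+o(1))\gamma\sum_wA_{uw}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counts}]
The conditions $p\gg p_r$ and $p\ll p_r$ say that $\sigma_r\to0$ and $\sigma_r\to\infty$. By \cite{BH1} we may assume that $d\le n^{2/5}$. We may also assume that $r\le\log n/\log d$: this is automatic in (ii), and in (i) we may lower $r$ to $\lfloor\log n/\log d\rfloor$.

Apply Lemma~\ref{expand} with $s=r+2$, and note that $n\gamma^2\delta^{2r+2}/\log^2\lambda=\Theta(\sigma_r^2)$. By (\ref{local}) and Lemma~\ref{increments},
\[ \|X^{>r}\|_2^2\le2\sum_v\big(\|g_v^{>r}\|_2^2+\|\Delta_v\|_2^2\big)=O(\sigma_r^2)+o(1). \]
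The function $X-X^{>r}$ is an isomorphism-invariant polynomial of degree at most $r$, so it lies in $\cL_r$. Lemma~\ref{close} now proves (i).

For the lower bound, project onto the stars with $r+1$ edges centered at $v$. The terms $Y_0,\dots,Y_r$ project to zero, and $Y_{r+2}$ is negligible. The projection of $Y_{r+1}$ has squared norm $(1+o(1))\delta^{2r+2}/(r+1)!$. A star has at most two centers, so summing over $v$ and using (\ref{local}) gives $\|X^{>r}\|_2^2\ge\Omega(\sigma_r^2)-o(1)$. The minimum in (ii) is $\|\alpha^{>r}\|_2^2$, and $\|\alpha^{>r}\|_2=\|X^{>r}\|_2+O(1)$ by Lemma~\ref{close}.
\end{proof}

\section{Concentration and anti-concentration of $\alpha(G_{n,m})$}

Here we prove Theorem~\ref{gnm}. By \cite[Theorem 1]{BH2}, which gives two-point concentration for $m>n^{5/4+\epsilon}$, we may assume that $m\le n^{4/3}$. Let $p=m/\binom n2$ and $d=np\sim2m/n$, and let $e(G)$ be the number of edges of $G$. Set
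\[ \sigma=\sqrt{32n}\,\frac{(\log d)^2}{d^2},\qquad W=\sum_v\sum_{u<w}A_{vu}A_{vw},\qquad c_2=\frac{\gamma^3}{\log\lambda}. \]
Then $\operatorname{Var}W\sim nd^2/2$ and $\operatorname{Var}(c_2W)\sim\sigma^2$. Write
\begin{equation}\label{decomp}
X=\EE X+c_1(e(G)-m)+c_2W+R,
\end{equation}
where the second term is the part of $X$ of degree one. By (\ref{local}), $c_1^2d\lesssim\gamma^2$, so $|c_1|\lesssim d^{-3/2}$. In Lemma~\ref{expand} we have $Y_2=\gamma^2(1-\EE_v)W+o(\delta^2)$. Taking $s=3$ there, we get
\begin{equation}\label{R}
\|R\|_2^2\le\sum_v\|(1-\EE_v)R\|_2^2=o(\sigma^2)+o(1).
\end{equation}
The next lemma transfers this estimate to each individual number of edges.

\begin{lem}\label{trace}
If $|m'-m|\le\sqrt m$, then every function $Y$ of $G$ satisfies
\[ \EE[Y\mid e(G)=m']^2=O\Big(\|Y\|_2^2+\sum_v\|(1-\EE_v)Y\|_2^2\Big). \]
\end{lem}

\begin{proof}
Let $\varphi=1\{e(G)=m'\}/\PP(e(G)=m')$, and note that $\PP(e(G)=m')=\Theta(m^{-1/2})$. Use hats for coefficients in the orthonormal basis, and let $v(J)$ be the number of vertices met by $J$. The expression in parentheses is $\sum_J(1+v(J))\hat Y(J)^2$. By Cauchy--Schwarz it suffices to bound
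\[ \sum_J\frac{\hat\varphi(J)^2}{1+v(J)}=\int_0^1\sum_Jt^{v(J)}\hat\varphi(J)^2\,dt=\int_0^1\EE[\varphi(G)\varphi(G_t)]\,dt. \]
Here $G_t$ is obtained by selecting each vertex with probability $1-t$ and resampling all pairs that contain a selected vertex. If $b\ge1$ vertices are selected, then $e(G_t)=m'$ with conditional probability $O((bd)^{-1/2})$. For uniform $t$, the number $b$ is uniform on $\{0,\dots,n\}$. So the integral is $O(\sqrt m\,(1/n+1/\sqrt{nd}))=O(1)$.
\end{proof}

Apply the lemma to $Y=|R|$, noting that $\|(1-\EE_v)|R|\|_2\le\|(1-\EE_v)R\|_2$. By (\ref{R}), $|R|$ has expectation $o(\sigma)+o(1)$ in $G_{n,m'}$ whenever $|m'-m|\le\sqrt m$.

In $G_{n,p}$ with $p\to0$ and $np\to\infty$, the variable $W/\sqrt{nd^2/2}$ is asymptotically standard normal (Janson \cite{J}; see \cite[Section 6.4]{JLR}). The same holds in $G_{n,m'}$. Indeed, a step of the random graph process that adds $uv$ changes $W$ by $\deg u+\deg v-2(n-2)p$. Within $O(\sqrt m)$ steps of time $m$, this change has second moment $O(d)$, and its conditional mean has expected absolute value $O(\sqrt m/n)$. So over these steps $W$ changes by $O(d+m^{1/4}\sqrt d)=o(d\sqrt n)$ in $L^1$.

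Let $w=\lceil d^{5/4}\rceil$, so that $c_1w=o(1)$. By (\ref{decomp}), for $|m'-m|\le w$ we have
\begin{equation}\label{Xm}
X(G_{n,m'})=\EE X+\sigma Z_n+o(1)\quad\text{whp},
\end{equation}
where $Z_n$ tends to $N(0,1)$ in distribution.

It remains to pass from $X$ to $\alpha$. If $d\le n^{1/5}$ then $\sigma\ge n^{1/10}$. In $G_{n,p}$ we have $|X-\alpha|=O(\ell)$ with probability $1-O(n^{-10})$, so this also holds whp in $G_{n,m}$. The theorem then follows from (\ref{Xm}).

Suppose now that $d>n^{1/5}$. Let $\mathcal J$ be $[m-w,m]$ or $[m,m+w]$, so that $\PP(e(G)\in\mathcal J)=\Theta(w/\sqrt m)$. We claim that $|\alpha-X-c_*|\le\frac12+o(1)$ holds whp conditional on $e(G)\in\mathcal J$.

By (\ref{Ah}), the event $\cA_{100}$ fails with probability $o(w/\sqrt m)$. So by (\ref{Xalpha}) it suffices to show that parts (i) and (iii) of Lemma~\ref{top}, for $h=100$, gain a factor $O(w/\sqrt m)$ when we add the condition $e(G)\in\mathcal J$. We may ignore events of probability $e^{-\Omega(\sqrt d)}$.
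\begin{itemize}
\item In the proof of (i), assume that all degrees are at most $2d$. Then $e(H')$ lies in a fixed interval of length $O(w)$. This event depends only on $H'$ and has probability $O(w/\sqrt m)$.
\item In the proof of (iii), assume that the number of edges meeting the at most $d$ new vertices is within $w$ of its mean. Then $e(H^+)$ lies in a fixed interval of length $O(w)$. This event has probability $O(w/\sqrt m)$ and is invariant under permutations of the vertices, so the symmetry argument applies conditional on it.
\end{itemize}
This proves the claim.

Consequently each of the two intervals contains an $m'$ for which, whp, $\alpha(G_{n,m'})$ is a nearest integer to $\EE X+c_*+\sigma Z_n+o(1)$. By monotonicity in the number of edges, $\alpha(G_{n,m})$ lies stochastically between these two variables. If $\sigma\to0$ we get concentration on two values, and if $\sigma\to\infty$ we get the central limit theorem. If $\sigma$ has a finite positive limit along a subsequence, then along it
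\[ \PP(\alpha(G_{n,m})\ge k)=\PP\big(\EE X+c_*+\sigma N(0,1)\ge k-\tfrac12\big)+o(1) \]
uniformly in $k$, which rules out concentration on two values. Finally, $\sigma\to0$ exactly when $m\gg n^{5/4}\log n$, and $\sigma\to\infty$ exactly when $m\ll n^{5/4}\log n$. This completes the proof of Theorem~\ref{gnm}.

\section{Conclusion}

We close with some matters that our arguments leave open.

\begin{itemize}
\item Given the parameters $\lambda$ and $a$, the function $\Phi$ can be evaluated in time $n^{O(\log n/\log d)}$, with the conditional expectations estimated by sampling. This is polynomial for $p>n^{-1+\epsilon}$ and quasi-polynomial in general. The parameters and the number $c$ depend only on $n$ and $p$, but we have no formula for $c$.
\begin{quest}
Can $\alpha(G_{n,p})$ be predicted to within two values in polynomial time whenever $np\to\infty$?
\end{quest}

\item The lower bound in Theorem~\ref{counts}(ii) is a statement about mean square error. Theorem~\ref{gnm} gives a distributional statement for $r=1$, and it would be interesting to have one for all $r$. In particular, is $p_2$ the threshold for two-point concentration conditional on the degree sequence?

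\item Our proof of Theorem~\ref{main} needs $d\ge d_0$, both to define the clusters and to make Lemma~\ref{step} a contraction. We do not know whether a comparable statistic exists for every constant degree.
\end{itemize}

\end{document}
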